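\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathsf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\bar\nabla}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Coexistence of austenite and martensite in arbitrary geometries: a Hadamard jump condition without an interface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
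In this work we study when austenite and martensite can coexist at zero energy in nonlinear elasticity, with no assumption on the regions occupied by the phases. For any compact set of martensitic wells, in any dimension, we prove that coexistence is possible if and only if, after an arbitrarily small enlargement of these wells, it is possible with a half-space of undeformed austenite. We deduce a Hadamard jump condition which requires no interface at all. As an application we solve the coexistence problem for cubic to tetragonal transformations: if the principal stretches are $\eta_1,\eta_1,\eta_2$, the phases are compatible in the sense of Ball and James if and only if $(\eta_1-1)(\eta_1\eta_2-1)\le0$.
\end{abstract}

\section{Introduction}
The purpose of this work is to understand for which lattice parameters austenite and martensite can be present together in a stress-free crystal. In nonlinear elasticity the energy density at the transformation temperature vanishes on $SO(3)$, which represents austenite, and on $K=\bigcup_iSO(3)U_i$, which represents the variants of martensite \cite{BJ1,BJ2}. The zero-energy states, or microstructures, are the gradient Young measures supported in $SO(3)\cup K$.

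Ball and James \cite{BJ3} call the two phases incompatible if every microstructure is either entirely austenite or entirely martensite. They prove that incompatibility forces a transition layer of volume comparable to that of the smaller phase, and hence makes the parent phase metastable. To apply this theory of hysteresis to a given transformation, one has to decide whether its wells are incompatible.

When the geometry is prescribed, the relevant tool is the Hadamard jump condition. Austenite can meet a homogeneous martensitic microstructure across a plane precisely when $\I+a\otimes n$ belongs to the quasiconvex hull $K^{qc}$. This case was analysed by Ball and Carstensen \cite{BC1,BC2}, and curved interfaces were constructed by Ball and Koumatos \cite{BK}. In general, however, the phases may be separated by a fractal set, or be mixed on infinitely many scales, and then rank-one connections are no longer necessary. Three wells without rank-one connections can form a microstructure \cite{BFJK}, and even across a plane the polyconvex hulls of the gradients on the two sides need not be rank-one connected \cite{IVV}. In two dimensions there is a satisfactory theory \cite{Sv,FS}. In three dimensions there are criteria for two wells \cite{Ma,DKMS}, but to our knowledge the coexistence problem has remained open for the cubic to tetragonal transformation. Ball and Carstensen have asked for more general and tractable jump conditions, with austenite-martensite interfaces among the intended applications \cite[Sec.~4]{BC3}, and have noted the lack of a suitable one in three dimensions \cite[Sec.~4]{BC4}.

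A related idea is the moving mask of Della Porta \cite{DP}. He observes that if a family of interfaces sweeps the body, and the displacement can be made constant on the austenite side of each of them, then its tangential derivatives vanish. This gives a jump condition for maps which are merely Lipschitz. In \cite{DP} the existence of the mask is a hypothesis, suggested by experiments. Here we borrow the term for a region of undeformed austenite, and show that such a region can always be constructed.

More precisely, we prove that austenite and $K$ are compatible if and only if every neighbourhood of $K$ can coexist with a half-space of undeformed austenite (Theorem \ref{thm:mask}). By moving a mask until it first touches the martensite, we then obtain a jump condition (Theorem \ref{thm:had}). It implies that whenever the phases coexist there are a unit vector $n$ and volume fractions $t_i$ with
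\begin{equation}\label{eq:intro}
\sum_it_i|U_i\xi|\ge|\xi|\quad\text{for all }\xi\perp n,\qquad \sum_it_i|(\cof U_i)n|\ge1 .
\end{equation}
The same holds for the matrices $U_i^{-1}$, with the same $n$ and possibly different fractions. In particular, the principal stretches $\lambda_1\le\lambda_2\le\lambda_3$ of the transformation must satisfy
\begin{equation}\label{eq:univ}
\lambda_1\lambda_2\le1\le\lambda_2\lambda_3 .
\end{equation}
For cubic to tetragonal transformations \eqref{eq:univ} is also sufficient (Theorem \ref{thm:cubic}). Thus no geometry, however irregular, enlarges the range of lattice parameters found for planar interfaces in \cite{BC1,BC2}.

The main difficulty is that the martensite may be so dispersed that no region of pure austenite is available. We then sweep with the level sets of a smoothed phase density, and show that somewhere on them the average strain is close to a symmetrised rank-one matrix. This step is related to the theorem of De Philippis and Rindler \cite{DR}, to Janson's martingale argument \cite{Ja}, and to recent work on concentrations \cite{AA,GR}. The closest of these is the paper of Gennaioli and Rindler \cite{GR}, who smooth by the heat flow. We need a statement at a prescribed level of the density, and we prove it directly. We then build a finite volume fraction from dilute ones, as in the differential scheme for composites (see \cite{Mi}).

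The paper is organised as follows. Section \ref{sec:pre} collects the results that we use. In Section \ref{sec:mask} we introduce planar masks and reduce their existence to a statement on dilute microstructures, which is proved in Section \ref{sec:dil}. Section \ref{sec:had} contains the jump condition, and Section \ref{sec:lat} its consequences for lattice parameters.

\section{Preliminaries}\label{sec:pre}
\subsection{Microstructures in nonlinear elasticity}
Throughout, $d\ge2$ and $K\subset\{F\in\R^{d\times d}:\det F>0\}$ is a nonempty compact set with
\[
SO(d)K=K,\qquad K\cap SO(d)=\varnothing .
\]
For small $\eps>0$, its closed $\eps$-neighbourhood $K^\eps$ has the same properties. We write $B_r=B_r(0)$, $e(z)=\sym\nabla z$, and $M$ for the uncentred maximal operator over balls. We also use the closed cone
\[
\Lambda=\{\sym(a\otimes n):a\in\R^d,\ |n|=1\}.
\]

A family $\nu=(\nu_x)_{x\in\Omega}$ of probability measures is a gradient Young measure if, on each ball in $\Omega$, it is generated by the gradients of a uniformly Lipschitz sequence. It is homogeneous if it does not depend on $x$. We set $\langle g,\nu_x\rangle=\int g\,d\nu_x$ and denote the barycentre by $\bar\nu_x$. The hull $K^{qc}$ is the set of barycentres of homogeneous gradient Young measures supported in $K$.

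\begin{proposition}[\cite{KP,Zh}]\label{prop:ym}
Let $H\subset\R^{d\times d}$ be compact and let $B$ be a ball.
\begin{enumerate}
\item[(i)] A measurable family of probability measures on $H$ is a gradient Young measure on $B$ if and only if $\bar\nu_x=\nabla y(x)$ for a Lipschitz map $y$ and, for a.e.\ $x$, $g(\bar\nu_x)\le\langle g,\nu_x\rangle$ for all quasiconvex $g$. Equality holds if $g$ is a minor.
\item[(ii)] If $\int_B\dist(\nabla y_j,H)\to0$, there are maps $\tilde y_j$, with a Lipschitz bound depending only on $H$, such that $\int_B|\nabla y_j-\nabla\tilde y_j|\to0$.
\end{enumerate}
\end{proposition}
By (ii) and a diagonal argument, gradient Young measures $\nu^j$ satisfying $\int_B\langle\dist(\cdot,H),\nu^j_x\rangle\,dx\to0$ converge weakly*, along a subsequence and together with their barycentres, to a gradient Young measure supported in $H$.

\begin{definition}[\cite{BJ3}]
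A \emph{microstructure} is a gradient Young measure supported in $SO(d)\cup K$. Its martensite fraction is $\theta(x)=\nu_x(K)$. The set $K$ is \emph{compatible with austenite} if there is a microstructure on a connected open set for which neither $\theta=0$ a.e.\ nor $\theta=1$ a.e.
\end{definition}

Let $f(F)=\dist(F,SO(d)\cup K)$. Let $\chi(F)=1$ if $F$ is strictly closer to $K$ than to $SO(d)$, and $\chi(F)=0$ otherwise. Both functions are frame-indifferent. If $\nabla y_j$ generates a microstructure, then $f(\nabla y_j)\to0$ in $L^1$ and $\chi(\nabla y_j)\rightharpoonup\theta$. Since $K$ has positive distance from $SO(d)$, and $\dist(\I+Z,SO(d))=|\sym Z|+O(|Z|^2)$, we have for all matrices $F,F',Z$
\begin{align}
f(F')+|\chi(F')-\chi(F)|&\le C\bigl(f(F)+|F-F'|\bigr),\label{eq:p1}\\
\chi(\I+Z)+|\sym Z|&\le C\bigl(|Z|^2+f(\I+Z)\bigr),\label{eq:p2}\\
\chi(\I+Z)+f(\I+Z)&\le C\bigl(|Z|^2+|\sym Z|\bigr).\label{eq:p3}
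\end{align}

\subsection{Rigidity and twinning}
\begin{proposition}\label{prop:rig}
Let $B$ be a ball.
\begin{enumerate}
\item[(i)] {\rm(\cite{FJM}, \cite[Sec.~2.4]{CS})} For $1<q<\infty$ and $y\in W^{1,q}(B;\R^d)$ there is $R\in SO(d)$ with $\|\nabla y-R\|_{L^q}\le C\|\dist(\nabla y,SO(d))\|_{L^q}$. In particular, a microstructure with $\theta=0$ in $B$ is a constant Dirac mass there.
\item[(ii)] {\rm(\cite{Te})} For $z\in W^{1,1}(B;\R^d)$ there are a skew matrix $W$ and $c\in\R^d$ with $\|z-Wx-c\|_{L^1}\le C\|e(z)\|_{L^1}$. A sequence for which $\|z\|_{L^1}+\|e(z)\|_{L^1}$ is bounded is precompact in $L^1$.
\item[(iii)] {\rm(\cite{Ri,MV})} Let $y:\R^d\to\R^d$ be Lipschitz, with $\det\nabla y\ge c>0$ a.e. There is a closed null set $\mathcal B$ with connected complement, such that each point outside $\mathcal B$ has a neighbourhood on which $y$ is a bi-Lipschitz homeomorphism onto an open set.
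\end{enumerate}
\end{proposition}

The following normalisation is used twice.
\begin{lemma}\label{lem:norm}
Let $y=x+z$ on $B_2$ and $\sigma\le1$. Suppose that $|\nabla z|\le C_0$ and $\int_{B_2}|\nabla z|^{3/2}+f(\nabla y)\le C_0\sigma$. After composing $y$ with a rigid motion we have
\[
\int_{B_2}|z|+|e(z)|+|\nabla z|^{3/2}+\chi(\nabla y)\le C\sigma ,
\]
where $C$ depends only on $C_0$ and $K$. The composition changes $e(z)$ by at most $C\sigma^{4/3}$ in $L^1$.
\end{lemma}
\begin{proof}
The bounds on $e(z)$ and $\chi$ follow from \eqref{eq:p2}. Take $W,c$ from Proposition \ref{prop:rig}(ii). Since $\|\nabla z\|_{L^1}\le C\sigma^{2/3}$, testing $\nabla z-W$ against a fixed bump function gives $|W|\le C\sigma^{2/3}$. Replace $y$ by $e^{-W}(y-c)$. The new displacement has modulus $|z-Wx-c|+O(|W|^2)$ and gradient $\nabla z-W+O(|W|^2+|W||\nabla z|)$. All the claims follow.
\end{proof}

\begin{proposition}[\cite{BJ1,BJ2}]\label{prop:twin}
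Let $d=3$.
\begin{enumerate}
\item[(i)] If $U=U^T>0$ has middle eigenvalue $1$, then $RU=\I+a\otimes n$ for some $R\in SO(3)$ and $a,n\in\R^3$.
\item[(ii)] For $\alpha,\beta,\gamma>0$, the quasiconvex hull of $SO(3)\diag(\alpha,\beta,\gamma)\cup SO(3)\diag(\beta,\alpha,\gamma)$ consists of the matrices $F$ with $\det F=\alpha\beta\gamma$, $F^TFe_3=\gamma^2e_3$ and $|F(e_1\pm e_2)|^2\le\alpha^2+\beta^2$.
\end{enumerate}
\end{proposition}

\subsection{Some preliminaries on the Poisson kernel}
Let $P_t(x)=c_d\,t(t^2+|x|^2)^{-(d+1)/2}$ be the kernel with Fourier transform $e^{-t|\xi|}$. For $g\in L^1\cap L^\infty(\R^d;\R^k)$ we write $g_t=P_t*g$. We denote by $\bn$ and $\bar\Delta$ the gradient and the Laplacian in $(x,t)$, so that $\bar\Delta g_t=0$. Double integrals are over $\R^d\times(0,\infty)$. We need two classical facts.

First, if $T(\xi)$ is smooth for $\xi\neq0$ and homogeneous of degree zero, then
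\begin{equation}\label{eq:ker}
t\,|\bn\,T(D)P_t|\le C\|T\|_{C^{d+2}(\mathbb S^{d-1})}\,P_t .
\end{equation}
Indeed, by scaling we may take $t=1$. The part of the symbol where $|\xi|\sim2^k$ contributes at most $C2^{k(d+1)}e^{-c2^k}(1+2^k|x|)^{-d-2}$ to the kernel. The sum over $k\in\mathbb Z$ is at most $C(1+|x|)^{-d-1}$.

Second, if $\Phi\in C^2(\R^k)$ vanishes near $0$, we have the Hardy--Stein identity
\begin{equation}\label{eq:hs}
\int\Phi(g)\,dx=\iint t\,\bar\Delta[\Phi(g_t)]\,dx\,dt .
\end{equation}
To see this, put $J(t)=\int\Phi(g_t)\,dx$. Then $J''=\int\bar\Delta[\Phi(g_t)]\,dx$, $J$ vanishes for large $t$, and $|tJ'|\le C\|g\|_{L^2}\|t\partial_tg_t\|_{L^2}\to0$ as $t\to0$. Hence $J(0)=\int_0^\infty tJ''\,dt$. Taking $\Phi''=w$, we get
\begin{equation}\label{eq:hs2}
\iint t\,w(m_t)|\bn m_t|^2\le\int m\,dx\int_0^\infty w(r)\,dr
\end{equation}
for scalar $m\ge0$ and every continuous $w\ge0$ vanishing near $0$.

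\section{Planar masks}\label{sec:mask}
In \cite{DP} a mask covers part of the body with undeformed austenite. We retain this property, but place no restriction on the uncovered part, which may contain both phases.

\begin{definition}
The set $K$ \emph{admits a planar mask} with normal $n$ if there is a microstructure on $\R^d$ such that $\nu_x=\delta_\I$ a.e.\ in $\{x\cdot n<0\}$, and $\theta>0$ on a set of positive measure.
\end{definition}

\begin{theorem}\label{thm:mask}
The set $K$ is compatible with austenite if and only if there is a unit vector $n$ such that $K^\eps$ admits a planar mask with normal $n$ for all small $\eps>0$.
\end{theorem}

\begin{remark}
The austenite well is not enlarged. The proof shows that either $K$ itself admits a planar mask, or the uncovered half-space can be filled with a homogeneous mixture whose average gradient is $\I+a\otimes n$. We do not know whether one can always take $\eps=0$. The applications below do not require it.
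\end{remark}

For the proof we need the following lemma. Similar selections of balls are used in \cite{DS,BJ3}.
\begin{lemma}\label{lem:frac}
If $K$ is compatible with austenite, then for every $s\in(0,1)$ there is a microstructure on $B_2$ with $\fint_{B_2}\theta=s$.
\end{lemma}
\begin{proof}
By connectedness there are a microstructure and a ball $B$ with $0<\fint_B\theta<1$. Let $\nabla y_j$ generate it on $B$, and put $\chi_j=\chi(\nabla y_j)$ and $f_j=f(\nabla y_j)1_B$. The measures of $\{\chi_j=0\}$ and $\{\chi_j=1\}$ stay away from zero, while that of $\{Mf_j>\|f_j\|_{L^1}^{1/2}\}$ tends to zero. Outside this last set we can therefore choose Lebesgue points $x_j^0,x_j^1$ of $\chi_j$, with values $0$ and $1$.

Shrink $B$ homothetically to either point. The mean of $\chi_j$ varies continuously, and tends to $0$ or to $1$ respectively. Hence it equals $s$ on some ball containing $x_j^0$ or $x_j^1$. The mean of $f_j$ on this ball tends to zero. Rescaling the ball to $B_2$ and passing to a subsequence gives the result.
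\end{proof}

We also need the next proposition, which is proved in Section \ref{sec:dil}.
\begin{proposition}\label{prop:dil}
Suppose that there are microstructures on $B_2$ whose martensite fractions satisfy
\begin{equation}\label{eq:doub}
0<\fint_{B_2}\theta_j\to0,\qquad\fint_{B_1}\theta_j\ge\frac12\fint_{B_2}\theta_j .
\end{equation}
Then there is $G=a\otimes n$, with $a\in\R^d$ and $|n|=1$, such that the following holds. For every $T>0$ there is a homogeneous gradient Young measure $e^{-T}\nu_A+(1-e^{-T})\nu_M$ with barycentre $e^{TG}$, where $\nu_A$ is a probability measure on $SO(d)$ and $\nu_M$ is a probability measure on
\[
K_T:=\bigcup_{0\le s\le T}Ke^{sG}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:mask}]
If $K^\eps$ admits a planar mask, it is compatible with austenite. Lemma \ref{lem:frac} then gives a gradient Young measure on $B_2$, supported in $SO(d)\cup K^\eps$, with mean martensite fraction $1/2$. Any weak* limit as $\eps\to0$ is a microstructure for $K$ with the same mean fraction. This proves one implication.

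Conversely, let $K$ be compatible with austenite. Suppose first that \eqref{eq:doub} holds for some sequence. Choose $T>0$ in Proposition \ref{prop:dil} so small that $K_T\subset K^\eps$. Let $\nu_x$ be the measure given there for $x\cdot n>0$, and let $\nu_x=\delta_\I$ for $x\cdot n<0$. Since $e^{TG}-\I$ is a multiple of $a\otimes n$, the barycentre is a gradient. By Proposition \ref{prop:ym}(i), this is a planar mask for $K^\eps$.

Suppose now that no sequence satisfies \eqref{eq:doub}. By scaling, there is $s_0\in(0,1)$ such that, for every microstructure and every ball in its domain,
\[
\fint_{B_{2r}(x)}\theta\le s_0\quad\Longrightarrow\quad\fint_{B_r(x)}\theta\le\frac12\fint_{B_{2r}(x)}\theta .
\]
Iterating this on the balls $B_r(x')$, where $x'\in B_r(x)$ is a Lebesgue point of $\theta$, we obtain
\begin{equation}\label{eq:clean}
\fint_{B_{2r}(x)}\theta\le2^{-d}s_0\quad\Longrightarrow\quad\theta=0\ \text{ a.e.\ in }B_r(x).
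\end{equation}
By Lemma \ref{lem:frac} there is a microstructure with $\fint_{B_2}\theta=2^{-d}s_0$. Let $x_0$ be a point of $\supp\theta$ closest to the origin. Then $1\le|x_0|<2$, and after a rotation $\nu_x=\delta_\I$ in $B_{|x_0|}$. By \eqref{eq:clean}, the mean of $\theta$ exceeds $2^{-d}s_0$ on every small ball centred at $x_0$. Hence any weak* limit of $(\nu_{x_0+rx})$ as $r\to0$ is a planar mask for $K$, with normal $x_0/|x_0|$.
\end{proof}

\section{Basic properties of dilute microstructures}\label{sec:dil}
We first describe the deformations that can be produced by a small amount of martensite.
\begin{definition}
A matrix $G$ is a \emph{growth direction} if for every $\eta>0$ there are $\tau\in(0,\eta)$ and a homogeneous gradient Young measure $\mu$ with
\begin{equation}\label{eq:growth}
|\bar\mu-\I-\tau G|+|\langle\chi,\mu\rangle-\tau|+\langle f,\mu\rangle\le\eta\tau .
\end{equation}
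\end{definition}
The set of growth directions is closed. It is invariant under the addition of a skew matrix $W$, as one sees by pushing $\mu$ forward under $F\mapsto e^{\tau W}F$.

The proof of Proposition \ref{prop:dil} rests on three lemmas. In the first, the level sets of $m_t(x)$ play the role of the moving interfaces. Each dyadic range of levels carries about the same weight, whereas the points at which the average strain is far from $\Lambda$ carry a bounded weight in total.

\begin{lemma}\label{lem:sweep}
For all $\kappa,\delta\in(0,1)$ there is $L>0$ with the following property. Let $z:\R^d\to\R^d$ be Lipschitz with compact support, $e=e(z)$, $h,m\in L^1\cap L^\infty(\R^d)$ and $s>0$. Assume that
\[
|e|\le m,\qquad0\le h\le m,\qquad\int h\ge\kappa\int m>0,\qquad m\ge s\ \text{ on }\{h>0\}.
\]
Then there is a point $(x,t)$ at which
\[
e^{-L}s\le m_t\le s,\qquad h_t\ge\frac\kappa4m_t,\qquad\dist(e_t,\Lambda)\le\delta m_t .
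\]
\end{lemma}
\begin{proof}
Multiplying by a constant and dilating, we may assume that $s=1$ and $\int m=1$. Put $p_t=e_t/m_t$, $q_t=h_t/m_t$ and $\gamma_t=(p_t,q_t)$, so that $|\gamma_t|^2\le2$. By the semigroup property,
\[
V(x,t):=\int P_t(x-x')\,m_t(x')\,|\gamma_t(x')-\gamma_{2t}(x)|^2\,dx'
=\bigl(P_t*(m_t|\gamma_t|^2)-m_{2t}|\gamma_{2t}|^2\bigr)(x).
\]
Thus $\int V\,dx=J(t)-J(2t)$, where $J(t)=\int m_t|\gamma_t|^2\,dx\in[0,2]$. It follows that
\begin{equation}\label{eq:var}
\iint V\,\frac{dx\,dt}t\le2\log2 .
\end{equation}

Fix $(x,t)$ and let $(p,q)=\gamma_{2t}(x)$. At the point $(x,2t)$, the vector $m_{2t}\bn q_{2t}$ is the gradient of the harmonic extension of $h-qm$. Hence it equals $(\bn P_t)*(h_t-qm_t)$. By \eqref{eq:ker} and the Cauchy--Schwarz inequality, $t\,m_{2t}|\bn q_{2t}|\le C(m_{2t}V)^{1/2}$. So \eqref{eq:var} gives
\begin{equation}\label{eq:q}
\iint t\,m_t|\bn q_t|^2\le C .
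\end{equation}

Suppose in addition that $\dist(p,\Lambda)>\delta$. Let $\Pi=\Pi(\xi)$ be the orthogonal projection onto $\xi^\perp$. Since $p-\Pi p\Pi\in\Lambda$, we have $|\Pi p\Pi|>\delta$. Therefore the derivatives of $T(\xi)=\Pi p\Pi/|\Pi p\Pi|^2$ on the unit sphere are bounded in terms of $\delta$. Since $e$ is a symmetrised gradient, $\Pi\hat e\Pi=0$, and so
\[
\hat m=T:(p\,\hat m-\hat e).
\]
By \eqref{eq:ker}, it follows that
\[
t|\bn m_{2t}(x)|\le C_\delta\,\bigl(P_t*|p\,m_t-e_t|\bigr)(x)\le C_\delta\bigl(m_{2t}(x)V(x,t)\bigr)^{1/2}.
\]
Using \eqref{eq:var} again, we obtain
\begin{equation}\label{eq:off}
\iint_{\{\dist(p_t,\Lambda)>\delta\}}t\,\frac{|\bn m_t|^2}{m_t}\le C_\delta .
\end{equation}

Now choose $\psi\in C_c((e^{-L},1);[0,1])$ with $\int\psi(r)\,dr/r\ge L-1$. Let $\Psi$ vanish near $0$ and satisfy $\Psi''(r)=\psi(r)/r$. Then $\Psi(r)\ge(L-2)r$ for $r\ge1$. Moreover,
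\[
b(r):=\Psi'(r)-\frac{\Psi(r)}r=\frac1r\int_0^r\psi
\]
vanishes for $r\le e^{-L}$ and lies between $0$ and $\min\{1,1/r\}$. By \eqref{eq:hs2}, the measure
\[
d\omega=t\,\Psi''(m_t)|\bn m_t|^2\,dx\,dt
\]
has mass at most $L$, and $\iint t\,b(m_t)^2|\bn m_t|^2/m_t\le L+1$. Since $m_t$ and $q_tm_t$ are harmonic,
\[
\bar\Delta\bigl[q_t\Psi(m_t)\bigr]=q_t\Psi''(m_t)|\bn m_t|^2+2b(m_t)\,\bn q_t\cdot\bn m_t .
\]
Apply \eqref{eq:hs} with $\Phi(h,m)=h\Psi(m)/m$, and estimate the last term by Cauchy--Schwarz and \eqref{eq:q}. For large $L$ this gives
\[
\iint q_t\,d\omega\ge(L-2)\kappa-C\sqrt{L+1}\ge\tfrac34\kappa L .
\]
As $q_t\le1$, we deduce that $\omega(\{q_t\ge\kappa/4\})\ge\kappa L/2$. On the other hand, $\omega(\{\dist(p_t,\Lambda)>\delta\})\le C_\delta$ by \eqref{eq:off}. Since $\omega$ is carried by $\{e^{-L}<m_t<1\}$, it suffices to take also $L>2C_\delta/\kappa$.
\end{proof}

The second lemma shows that a weighted average of a dilute configuration can be realised with affine boundary values. The reason is that random translates of such a configuration hardly overlap.

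\begin{lemma}\label{lem:super}
Let $y_j=x+z_j$ be uniformly Lipschitz on $B_2$, let $0<\sigma_j\to0$, and let $\varphi\in C_c^\infty(B_1)$ be a probability density. Assume that
\begin{gather*}
\int_{B_2}|\nabla z_j|^{3/2}\le C\sigma_j,\qquad\int_{B_2}f(\nabla y_j)=o(\sigma_j),\\
\frac1{\sigma_j}\int\varphi\,\chi(\nabla y_j)\to\alpha>0,\qquad\frac1{\sigma_j}\int\varphi\,e(z_j)\to\alpha E .
\end{gather*}
Then $E$ is a growth direction.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:norm} and Proposition \ref{prop:rig}(ii) we may assume that $z_j/\sigma_j\to v$ in $L^1(B_2)$. The function $\bar v(x)=\int\varphi(h)v(x+h)\,dh$ is smooth in $B_1$. Its first order Taylor polynomial $\ell$ at $0$ satisfies $e(\ell)=\alpha E$.

Fix a small $r>0$ and an integer $N$. Let $h_1,\dots,h_N$ be independent random points with density $\varphi$. On $B_r$ define
\[
w=\sum_iz_j(\cdot+h_i),\quad Z_i=\nabla z_j(\cdot+h_i),\quad\chi_i=\chi(\I+Z_i),\quad
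\mathcal R=\sum_if(\I+Z_i)+\sum_{i\ne k}|Z_i||Z_k| .
\]
Let $\zeta\in C_c^\infty(B_r;[0,1])$ equal $1$ outside a boundary layer $A$ of width $r^{3/2}$, with $|\nabla\zeta|\le Cr^{-3/2}$. Set
\[
u=\zeta w+(1-\zeta)N\sigma_j\ell .
\]
As $u$ is affine near $\partial B_r$, the distribution $\mu$ of $\I+\nabla u$ over $B_r$ is a homogeneous gradient Young measure. Its barycentre is $\I+\tau\nabla\ell/\alpha$, where $\tau=N\sigma_j\alpha$. We estimate
\[
\mathcal D:=f(\I+\nabla u)+\Bigl|\chi(\I+\nabla u)-\sum_i\chi_i\Bigr| ,
\]
denoting by $C$ constants independent of $r$, $N$ and $j$.

We claim that $\mathcal D\le C_N\mathcal R$ in $B_r\setminus A$. If two of the $\chi_i$ equal $1$, this holds because $\mathcal R\ge c>0$. Otherwise we may relabel so that $\chi_i=0$ for $i\ge2$. Then the product $(\I+Z_N)\cdots(\I+Z_1)$ is within $C_N\mathcal R$ both of $\I+\sum_iZ_i$ and of $R(\I+Z_1)$, for some rotation $R$. The claim follows from \eqref{eq:p1} and frame-indifference.

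In $A$ we apply \eqref{eq:p3} to $\zeta\sum_iZ_i$, and then use \eqref{eq:p1}, \eqref{eq:p2} and $|\bar v-\ell|\le Cr^2$. This gives
\[
\mathcal D\le C\Bigl(\mathcal R+\sum_i|Z_i|^2+N\sigma_j+r^{-3/2}|w-N\sigma_j\bar v|\Bigr).
\]
Uniformly in $B_r$ we have $\E|Z_i|^2\le C\sigma_j$, $\E|Z_i|\le C\sigma_j^{2/3}$ and $\E f(\I+Z_i)=o(\sigma_j)$. By independence, $\E\mathcal R=o(\sigma_j)$ for fixed $N$. Since $|A|\le Cr^{1/2}|B_r|$, we obtain
\[
\limsup_{j\to\infty}\frac1{N\sigma_j}\E\fint_{B_r}\mathcal D\le Cr^{1/2}+Cr^{-3/2}\,\E\fint_{B_r}\Bigl|\frac1N\sum_iv(\cdot+h_i)-\bar v\Bigr| .
\]
The last term tends to zero as $N\to\infty$, by the law of large numbers and dominated convergence.

Finally, the random variables $\sigma_j^{-1}\fint_{B_r}\chi_i$ are independent and bounded by $Cr^{-d}$, and their mean is $\alpha+O(r)+o(1)$. Hence
\[
\limsup_{j\to\infty}\E\Bigl|\frac1{N\sigma_j}\sum_i\fint_{B_r}\chi_i-\alpha\Bigr|\le Cr+Cr^{-d}N^{-1/2}.
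\]
Given $\eta>0$, choose first $r$, then $N$, and then $j$. Some realisation of $\mu$ then satisfies \eqref{eq:growth} with $G=\nabla\ell/\alpha$ and $\tau<\eta$. Since $\sym G=E$, the proof is complete.
\end{proof}

The third lemma repeats a dilute transformation in the remaining austenite. As in \cite{DP}, material which has already transformed does not transform again.

\begin{lemma}\label{lem:grow}
Every growth direction $G$ has the property stated in the last sentence of Proposition \ref{prop:dil}.
\end{lemma}
\begin{proof}
Constants may depend on $G$ and $T$. Take $\mu$ and $\tau$ as in \eqref{eq:growth}. Translating $\mu$, using \eqref{eq:p1} and replacing $\eta$ by $C\eta$, we may assume that $\bar\mu=Q:=e^{\tau G}$. Let $N=\lfloor T/\tau\rfloor$, and let $X_1,\dots,X_N$ be independent with law $\mu$. Let $k^*$ be the first $k$ for which $\chi(X_k)=1$ or $\sum_{i\le k}f(X_i)\ge1$, with $k^*=N$ if there is none. Define $Y_0=\I$ and
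\[
Y_k=Y_{k-1}X_k\quad\text{for }k\le k^*,\qquad Y_k=Y_{k-1}Q\quad\text{for }k>k^* .
\]
If $g$ is quasiconvex, so is $F\mapsto g(YFQ^{N-k})$ for each matrix $Y$. Conditioning on $X_1,\dots,X_{k-1}$ therefore shows that $\E\,g(Y_kQ^{N-k})$ is nondecreasing in $k$. Hence $\E\,g(Y_N)\ge g(Q^N)$. By Proposition \ref{prop:ym}(i), the law of $Y_N$ is a homogeneous gradient Young measure with barycentre $Q^N$.

Put $S=\sum_{i\le N}f(X_i)$, so that $\E S\le C\eta$. Each $X_i$ with $i<k^*$ is within $f(X_i)$ of a rotation, and these errors sum to less than $1$. Thus
\[
\dist(Y_{k^*-1},SO(d))\le C\min\{S,1\},\qquad|Y_N|=|Y_{k^*-1}X_{k^*}Q^{N-k^*}|\le C(1+S).
\]
Let $\mathcal A$ be the event that $\chi(X_i)=0$ for all $i\le N$. Then
\[
\dist(Y_N,SO(d))\le CS\quad\text{on }\mathcal A,\qquad\dist(Y_N,K_T)\le CS\quad\text{off }\mathcal A .
\]
Indeed, for $S<1$ this follows from the definition of $k^*$, and for $S\ge1$ from the bound on $|Y_N|$. As $\eta\to0$, the probability $(1-\langle\chi,\mu\rangle)^N$ of $\mathcal A$ tends to $e^{-T}$, and $Q^N\to e^{TG}$. A weak* limit of the laws of $Y_N$ is the required measure.
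\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dil}]
By Lemma \ref{lem:grow}, it is enough to find a growth direction in $\Lambda$. Let $\vartheta_j=\int_{B_2}\theta_j$ and $\sigma_j=\vartheta_j^{1/2}$. By \eqref{eq:doub} and Proposition \ref{prop:ym}(ii), there are uniformly Lipschitz maps $y_j$ for which $\chi_j=\chi(\nabla y_j)$ and $f_j=f(\nabla y_j)$ satisfy
\[
\int_{B_2}\chi_j\le2\vartheta_j,\qquad\int_{B_1}\chi_j\ge2^{-d-2}\vartheta_j,\qquad\int_{B_2}f_j\le\vartheta_j^2 .
\]
Normalise $y_j$ by Proposition \ref{prop:rig}(i) with $q=3/2$, and then by Lemma \ref{lem:norm} with $\sigma=\vartheta_j$. Fix $\zeta\in C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$, and set
\begin{gather*}
z_j=\zeta\,(y_j-x),\qquad g_j=|e(z_j)|+|\nabla z_j|^{3/2}+(\chi_j+f_j/\sigma_j)1_{B_2},\\
m_j=g_j+\sigma_j1_{\{Mg_j>\sigma_j\}},\qquad h_j=\chi_j1_{B_1}.
\end{gather*}
Then $\int g_j\le C\vartheta_j$, and the weak type inequality for $M$ gives $\int m_j\le C\vartheta_j$. So $\int h_j\ge\kappa\int m_j$, with $\kappa\in(0,1)$ independent of $j$.

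Fix $\delta\in(0,1)$ and let $c_0=\frac12\int_{B_1}P_1$. For large $j$, Lemma \ref{lem:sweep} applies with $s=c_0\sigma_j$. It gives a point $(x_j,t_j)$ at which the harmonic extension of $m_j$ takes a value
\[
\bar m_j\in[c_0e^{-L}\sigma_j,\,c_0\sigma_j].
\]
The lower bound and $\bar m_j\le C\vartheta_jt_j^{-d}$ show that $t_j\to0$. The upper bound shows that $B_{t_j}(x_j)$ is not contained in $\{Mg_j>\sigma_j\}$. Therefore
\begin{equation}\label{eq:tail}
\fint_{B_{Rt_j}(x_j)}g_j\le\sigma_j\qquad\text{for all }R\ge1 .
\end{equation}
Summing over dyadic annuli, we see that the complement of $B_{Rt_j}(x_j)$ contributes at most $C\sigma_j/R$ to $(P_{t_j}*g_j)(x_j)$. Fix $R$, independent of $j$, so that this is at most $\min\{\delta,\kappa/8\}\bar m_j$.

Choose $\varphi_0\in C_c^\infty(B_{2R})$ with $0\le\varphi_0\le P_1$ and $\varphi_0=P_1$ on $B_R$. Put $\varphi_j=t_j^{-d}\varphi_0((\cdot-x_j)/t_j)$. The conclusions of Lemma \ref{lem:sweep} yield
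\begin{equation}\label{eq:avg}
\int\varphi_jh_j\ge\frac\kappa8\bar m_j,\qquad\Bigl|\int\varphi_je(z_j)\Bigr|\le\bar m_j,\qquad\dist\Bigl(\int\varphi_je(z_j),\Lambda\Bigr)\le2\delta\bar m_j .
\end{equation}
In particular $B_{2Rt_j}(x_j)$ meets $B_1$. For large $j$ we thus have $B_{4Rt_j}(x_j)\subset B_{3/2}$, where $z_j=y_j-x$.

Rescale $B_{4Rt_j}(x_j)$ to $B_2$ and normalise the weight. By \eqref{eq:tail}, \eqref{eq:avg} and $h_j\le\chi_j$, a subsequence satisfies the hypotheses of Lemma \ref{lem:super}. We obtain a growth direction $E_\delta$ with
\[
|E_\delta|\le8/\kappa,\qquad\dist(E_\delta,\Lambda)\le16\delta/\kappa .
\]
Letting $\delta\to0$ gives a growth direction $\sym(a\otimes n)$. Hence $a\otimes n$ is a growth direction too.
\end{proof}

\section{A generalized Hadamard condition}\label{sec:had}
We can now state the jump condition.
\begin{theorem}\label{thm:had}
Let $K$ be compatible with austenite. Then there are a unit vector $n$ and probability measures $\mu,\mu'$ on $K$ such that, for all $\xi\perp n$,
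\begin{align}
\int\xi\cdot F\xi\,d\mu&\ge|\xi|^2,&\int n\cdot(\cof F)n\,d\mu&\ge1,\label{eq:had1}\\
\int\xi\cdot F^{-1}\xi\,d\mu'&\ge|\xi|^2,&\int n\cdot(\cof F^{-1})n\,d\mu'&\ge1.\label{eq:had2}
\end{align}
\end{theorem}
\begin{remark}
For a classical interface we have $F=\I+a\otimes n\in K$, and $\mu=\mu'=\delta_F$ gives equality everywhere. The inequalities allow for rotated austenite mixed with the martensite, which shortens tangential lengths and areas on average.
\end{remark}

For the proof we need the following lemma. As in \cite{DP}, it concerns the tangential derivatives of a displacement which vanishes behind the mask. Our masks are expanding spheres, and we average over them with an exponential weight of Carleman type.

\begin{lemma}\label{lem:touch}
Let $H$ be a compact set of matrices disjoint from $SO(d)$. Let $y$ be Lipschitz near $0$, and let $(\nu_x)$ be a measurable family of probability measures on $SO(d)\cup H$ with
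\[
\bar\nu_x=\nabla y(x),\qquad\langle\cof,\nu_x\rangle=\cof\nabla y(x)\qquad\text{a.e.}
\]
Suppose that $y(x)=x$ and $\nu_x=\delta_\I$ in a ball $D=B_{2\rho}(-2\rho n)$, where $|n|=1$, and that $0$ lies in the support of $\theta(x)=\nu_x(H)$. Then \eqref{eq:had1} holds for some probability measure $\mu$ on $H$.
\end{lemma}
\begin{proof}
Choose coordinates with $n=e_d$. Put $z=y-x$ and $w(x)=\int|F-\I|^2\,d\nu_x$. A rotation $R$ satisfies $2\sym(R-\I)=-(R-\I)^T(R-\I)$. Its last column is the vector product of the others, so that also
\[
|R-\I|^2\le C\sum_{i<d}|Re_i-e_i|^2=-2C\sum_{i<d}(R-\I)_{ii}.
\]
As $H$ is compact and does not contain $\I$, integration against $\nu_x$ gives
\begin{equation}\label{eq:w}
|e(z)|\le Cw,\qquad w\le C\theta-C'\sum_{i<d}\partial_iz_i .
\end{equation}

Let $\psi(x)=|x+\rho n|-\rho$, which is positive outside $D\cup\{0\}$. Given $\eps\in(0,1/4)$, choose $r$ so small that $|\nabla\psi-n|\le\eps$ in $B_r$. Let $\zeta\in C_c^\infty(B_r;[0,1])$ equal $1$ near $0$, and set
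\[
\phi=\zeta e^{-k\psi},\qquad\Theta_k=\int\phi\,\theta .
\]
There is $\beta>0$ such that $\psi\ge2\beta$ on $\supp\nabla\zeta\setminus D$. Since $0\in\supp\theta$, we have $\Theta_k\ge ce^{-k\beta}$, with $c>0$ independent of $k$. As $z=0$ in $D$, it follows that $\int|\nabla\zeta|e^{-k\psi}|z|=o(\Theta_k)$ as $k\to\infty$. Below, $C$ is independent of $\eps$ and $k$.

Let $b$ be a unit vector with $b\cdot n\ge1/2$. Then $\partial_b\psi\ge1/4$ in $B_r$ and $\partial_b|b\cdot z|\le|e(z)|$. Integration by parts gives $\frac k4\int\phi|b\cdot z|\le\int\phi|e(z)|+o(\Theta_k)$. Summing over a basis of such vectors, we get
\[
k\int\phi|z|\le C\int\phi w+o(\Theta_k).
\]
Consequently, if $g=\nabla\cdot X$ is bounded, with $X\cdot n=0$ and $|X|\le C|z|$, then
\begin{equation}\label{eq:tan}
\Bigl|\int\phi g\Bigr|\le C\eps k\int\phi|z|+o(\Theta_k)\le C\eps\int\phi w+o(\Theta_k).
\end{equation}
This applies to $g=\xi\cdot\nabla y\,\xi-1$ for unit vectors $\xi\perp n$. It also applies to $g=n\cdot(\cof\nabla y)n-1$, which is a sum of minors of $(\partial_lz_i)_{i,l<d}$.

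Combining \eqref{eq:w} and \eqref{eq:tan}, we find that $\int\phi w\le C\Theta_k$ for $\eps$ small and $k$ large. For such $k$ the right-hand side of \eqref{eq:tan} is at most $C\eps\Theta_k$. Consider the probability measure on $H$ given by
\[
\mu_\eps=\frac1{\Theta_k}\int\phi(x)\,\nu_x|_H\,dx .
\]
The functions $\xi\cdot F\xi-1$ and $n\cdot(\cof F)n-1$ are nonpositive on $SO(d)$. By \eqref{eq:tan}, their integrals with respect to $\mu_\eps$ are therefore at least $-C\eps$. Any weak* limit of $\mu_\eps$ as $\eps\to0$ satisfies \eqref{eq:had1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:had}]
By compactness it suffices to prove the conclusion for $K^\eps$, for every small $\eps>0$. Let $\nu$ be a planar mask for $K^\eps$, given by Theorem \ref{thm:mask}, and let $\nabla y=\bar\nu_x$. Since $\det\nabla y=\langle\det,\nu_x\rangle\ge c>0$, Proposition \ref{prop:rig}(iii) applies to $y$.

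The open set $\Omega_A=\R^d\setminus\supp\theta$ and its complement both have positive measure. Hence the connected set $\R^d\setminus\mathcal B$ contains a point of $\partial\Omega_A$. Take a point of $\Omega_A$ very close to it, and expand a ball about that point until it touches $\supp\theta$. The contact point lies outside $\mathcal B$. After translating the origin to it and composing $y$ with a rigid motion, we can apply Lemma \ref{lem:touch} with $H=K^\eps$. This gives \eqref{eq:had1}.

Near the origin, $y$ has a Lipschitz inverse, which is the identity on a smaller ball with the same normal $n$. Let $\nu'_{y(x)}$ be the image under $F\mapsto F^{-1}$ of the probability measure $\det F\,d\nu_x(F)/\det\nabla y(x)$. The minors relations for $\nu_x$ give
\[
\bar\nu'_{y(x)}=\frac{(\cof\nabla y)^T}{\det\nabla y}=(\nabla y)^{-1},\qquad
\langle\cof,\nu'_{y(x)}\rangle=\frac{(\nabla y)^T}{\det\nabla y}=\cof\bigl((\nabla y)^{-1}\bigr).
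\]
Thus Lemma \ref{lem:touch} applies to $y^{-1}$ and $\nu'$, with $H=\{F^{-1}:F\in K^\eps\}$. This gives \eqref{eq:had2}.
\end{proof}

For finitely many variants the rotations can be eliminated.
\begin{corollary}\label{cor:var}
Let $K=\bigcup_{i=1}^NSO(d)U_i$, with $U_i=U_i^T>0$, be compatible with austenite. Then there are a unit vector $n$ and probability vectors $(t_i)$, $(t_i')$ such that \eqref{eq:intro} holds, and also holds with $t_i',U_i^{-1}$ in place of $t_i,U_i$.
\end{corollary}
\begin{proof}
Let $t_i$ and $t_i'$ be the masses given to the $i$-th well by $\mu$ and $\mu'$. If $F=RU_i$, then $\cof F=R\cof U_i$ and $F^{-T}=RU_i^{-1}$. The integrands in \eqref{eq:had2} do not change when $F^{-1}$ is replaced by $F^{-T}$. The claim now follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Coexistence and lattice parameters}\label{sec:lat}
In this section we apply the previous results in dimension three. The construction used for sufficiency in the next theorem is due to Ball and Carstensen \cite{BC1,BC2}. What is new is necessity in arbitrary geometries.

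\begin{theorem}\label{thm:cubic}
Let $d=3$, and suppose that every matrix in $K$ has singular values $\lambda_1\le\lambda_2\le\lambda_3$. If $K$ is compatible with austenite, then \eqref{eq:univ} holds. If, in addition, $K$ contains all diagonal matrices whose entries are a permutation of $\lambda_1,\lambda_2,\lambda_3$, the following are equivalent:
\begin{enumerate}
\item[(i)] $K$ is compatible with austenite;
\item[(ii)] $\lambda_1\lambda_2\le1\le\lambda_2\lambda_3$;
\item[(iii)] $\I+a\otimes n\in K^{qc}$ for some $a,n\in\R^3$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $F\in K$, the operator norms of $\cof F$ and $\cof F^{-1}$ are $\lambda_2\lambda_3$ and $(\lambda_1\lambda_2)^{-1}$. Hence Theorem \ref{thm:had} gives the first assertion, and shows that (i) implies (ii).

Assume (ii). By Proposition \ref{prop:twin}(i), it suffices to find a positive diagonal matrix in $K^{qc}$ with middle eigenvalue $1$. This is immediate if $\lambda_2=1$. If $\lambda_2<1$, then $\lambda_3>1$, and so $1+\lambda_2^2\lambda_3^2\le\lambda_2^2+\lambda_3^2$. Proposition \ref{prop:twin}(ii) gives $\diag(1,\lambda_2\lambda_3,\lambda_1)\in K^{qc}$, and we have $\lambda_1<1\le\lambda_2\lambda_3$. If $\lambda_2>1$, the same argument applies to $\diag(1,\lambda_1\lambda_2,\lambda_3)$. This proves (iii).

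Finally, assume (iii). Place $\delta_\I$ on one side of a plane orthogonal to $n$. On the other side place a homogeneous gradient Young measure supported in $K$ with barycentre $\I+a\otimes n$. By Proposition \ref{prop:ym}(i) this is a microstructure, so (i) holds.
\end{proof}

\begin{corollary}
Let $U_i=\eta_1\I+(\eta_2-\eta_1)e_i\otimes e_i$, $i=1,2,3$, where $\eta_1,\eta_2>0$ are distinct. The tetragonal wells $\bigcup_iSO(3)U_i$ are compatible with austenite if and only if
\[
(\eta_1-1)(\eta_1\eta_2-1)\le0 .
\]
\end{corollary}
\begin{proof}
The numbers $\lambda_1\lambda_2$ and $\lambda_2\lambda_3$ are $\eta_1^2$ and $\eta_1\eta_2$, in some order.
\end{proof}

Theorem \ref{thm:cubic} also settles the cubic to orthorhombic transformations whose axes are the cube edges, and the isotropic sets $SO(3)\,U\,SO(3)$. For any other symmetry, failure of \eqref{eq:univ} still gives the incompatibility on which the metastability theory of \cite{BJ3} rests. For small strains we recover the jump condition of the geometrically linear theory, with the convex hull of the transformation strains on the martensite side.

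\begin{corollary}
Let $E_1,\dots,E_N$ be nonzero symmetric $3\times3$ matrices whose convex hull does not meet $\Lambda$. Then $\bigcup_iSO(3)(\I+sE_i)$ is incompatible with austenite for all small $s>0$.
\end{corollary}
\begin{proof}
Otherwise apply Corollary \ref{cor:var} along a sequence $s\to0$, and expand to first order in $s$. In the limit there is a plane on which $\sum t_iE_i$ is nonnegative and $\sum t_i'E_i$ is nonpositive. The middle eigenvalues of these two matrices are then nonnegative and nonpositive respectively. Hence some matrix on the segment joining them has middle eigenvalue zero. Such a matrix belongs to $\Lambda$, a contradiction.
\end{proof}

\begin{remark}
Outside the class covered by Theorem \ref{thm:cubic}, we do not claim that \eqref{eq:had1}--\eqref{eq:had2} are sufficient for coexistence. Our arguments also use that one of the two phases is a single well. They do not treat a boundary with microstructure on both sides, such as a general grain boundary in a martensitic polycrystal.
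\end{remark}

\end{document}
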